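\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amsthm,amssymb,enumerate,geometry}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{quest}[thm]{Question}

\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\V}{\mathbb{V}}
\newcommand{\E}{\mathbb{E}}
\renewcommand{\Pr}{\mathbb{P}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cQ}{\mathcal{Q}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cZ}{\mathcal{Z}}
\newcommand{\iid}{i.i.d.}
\newcommand{\inte}{\operatorname{int}}
\newcommand{\head}[1]{\medskip\noindent\textbf{#1.}}

\title{Finitary codings with no loss of entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
We prove that a countable-valued finitary factor of an \iid\ process over a countably infinite amenable group is a finitary factor of every countable-valued \iid\ process of equal or greater entropy. This answers a question of Meyerovitch and Spinka, who obtained such codings with an arbitrarily small loss of entropy. We also remove the loss in their setting of nice amenable permutation groups, and we show that the source may be a Markov random field. For example, every finite-valued ergodic Markov random field on $\Z^d$ has an \iid\ finitary factor of full entropy, and the critical Ising model and an \iid\ process of the same entropy are finitary factors of one another.
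\end{abstract}

\maketitle

\section{Introduction}

Van den Berg and Steif~\cite{BS} proved that the Ising model on $\Z^d$ can be coded finitarily from an \iid\ source exactly when its Gibbs measure is unique, and asked whether a finite-valued source is enough at the critical temperature. Meyerovitch and Spinka~\cite{MS} settled this by a general theorem: over a countable amenable group, any finite-entropy finitary factor $X$ of an \iid\ process can be coded from an \iid\ source of entropy at most $h(X)+\epsilon$, for any $\epsilon>0$. They asked whether one may take $\epsilon=0$ \cite[Question~8.1]{MS}.\footnote{Numbered references to \cite{MS} follow the arXiv version of January 2022.} We show that one may, and that entropy is the only constraint on the source.

\begin{thm}\label{thm:groups}
Let $\Gamma$ be a countably infinite amenable group. Let $X$ be a countable-valued $\Gamma$-process which is a finitary factor of an \iid\ process, and let $Z$ be a countable-valued \iid\ process. Then $X$ is a finitary factor of $Z$ if and only if $h(Z)\ge h(X)$.
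\end{thm}

The question was open even for finite-valued $\Z$-processes. As far as we know, sources of equal entropy were previously available only through finitary isomorphism theorems, such as those for \iid\ processes~\cite{KS79,Sew}, Markov chains~\cite{KSM,SpM} and finitely dependent $\Z$-processes~\cite{Smo,MS}. No theorem of that kind can yield Theorem~\ref{thm:groups}, because Gabor~\cite{Gab} constructed a finitary factor of an \iid\ $\Z$-process which is not finitarily isomorphic to an \iid\ process.

The main theorem of~\cite{MS} concerns processes indexed by a countable set $\V$ and invariant under a \textbf{nice} amenable group of permutations of $\V$ (see Section~\ref{sec:defs}). One example is an amenable group acting on itself. Another is the automorphism group of a connected, locally finite, transitive amenable graph with \textbf{uniquely centered balls}, meaning that balls of equal radius with distinct centers never coincide. We sharpen that theorem in the same generality.

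\begin{thm}\label{thm:main}
Let $\Gamma$ be a nice amenable group of permutations of a countably infinite set $\V$. Let $X$ be a countable-valued process which is a finitary factor of an \iid\ process.
\begin{enumerate}[(i)]
\item $X$ is a finitary factor of every countable-valued \iid\ process $Z$ which takes more than two values and has $h(Z)\ge h(X)$.
\item For every $\epsilon>0$, there is a process $X'$ with $H(X'_v)\le\epsilon$ such that $(X,X')$ is finitarily isomorphic to a countable-valued \iid\ process of entropy exactly $h(X)$. The latter can be taken finite-valued if $h(X)<\infty$.
\end{enumerate}
\end{thm}

Part (ii) with entropy at most $h(X)+\epsilon$ is \cite[Theorem~1.2]{MS}, so the new content lies in the case $h(X)<\infty$. Question~8.1 of~\cite{MS} also asks whether $X'$ can have zero entropy. In the literal sense this fails for Gabor's example, since such an $X'$ would be constant (Lemma~\ref{lem:positive}). Part (ii) shows that it holds when the entropy of $X'$ is measured relative to $X$.

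Our proof uses only the Markov property of the source, together with the existence of suitable markers. It therefore gives a finitary form of Sinai's factor theorem.

\begin{thm}\label{thm:markov}
Let $\Gamma$ and $X$ be as in Theorem~\ref{thm:main}, and let $Z$ be a finite-valued ergodic Markov random field. Assume one of the following:
\begin{enumerate}[(a)]
\item $\Gamma$ is a torsion-free group acting on itself, such as $\Z^d$.
\item $Z$ has finite energy, and $\Gamma$ either has finite stabilizers or is the automorphism group of a graph with uniquely centered balls.
\end{enumerate}
Then $X$ is a finitary factor of $Z$ if and only if $h(Z)\ge h(X)$.
\end{thm}

Case (b) allows two-valued \iid\ sources in both of the examples above. Case (a) extends a theorem of del Junco~\cite{dJ}, in which $\Gamma=\Z^2$ and the target is \iid\ of strictly smaller entropy. Ergodicity of the source alone would not suffice \cite[Theorem~1.3]{Gab}. Combining Theorems~\ref{thm:groups} and~\ref{thm:markov} with~\cite{BS} gives the following.

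\begin{cor}\label{cor:ising}
Let $X$ be the plus state of the Ising model on $\Z^d$ at any positive temperature, and let $Z$ be a countable-valued \iid\ process with $h(Z)=h(X)$. Then $Z$ is a finitary factor of $X$. If the Gibbs measure is unique, as it is at criticality, then $X$ is also a finitary factor of $Z$.
\end{cor}

As in Keane and Smorodinsky~\cite{KS77}, we extend a partial code in stages by means of their marriage lemma. That lemma needs independent blocks, which the target does not have. In~\cite{MS}, these are created by adjoining coding lengths and markers to $X$, and this is where the $\epsilon$ is spent. Our approach is to keep, alongside the partial code $\phi$, a finitary way of completing $\phi(Z)$ to a copy of $X$ using unlimited auxiliary randomness $U$. To extend $\phi$, we apply the marriage lemma to $Z$ and a block approximation of this copy, and then resample $(Z,U)$ on large tiles to agree with the new coupling. The resampling preserves the law of $(Z,U)$, so applying the old map to the result gives a new copy of $X$. Most of the new copy is determined by $Z$ alone, and in the limit $U$ disappears.

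\subsection{Organization of the paper}
Section~\ref{sec:defs} fixes notation and states the results that we quote. Section~\ref{sec:tilings} contains three lemmas on tilings and entropy. In Section~\ref{sec:coding} we prove a coding theorem for sources with sparse markers, and in Section~\ref{sec:markers} we construct such markers. The theorems above are deduced in Section~\ref{sec:completing}. Section~\ref{sec:open} lists some questions that we could not settle.

\section{Definitions and notation}\label{sec:defs}

Throughout, $\V$ is a countably infinite set with a base point $v_0$, and $\Gamma$ is a group of permutations of $\V$. As in \cite[Section~5]{MS}, we take $\Gamma$ to be closed under pointwise convergence. A \textbf{process} is a random configuration on $\V$ whose law is invariant under the action $(gx)_v=x_{g^{-1}v}$. Processes considered together are always jointly invariant. A process is \textbf{aperiodic} if, almost surely, only the identity fixes it.

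\head{Nice groups}
Write $\Gamma_v$ for the stabilizer of $v$. The group $\Gamma$ is \textbf{nice} if it is transitive, if $|\Gamma_uv|=|\Gamma_vu|<\infty$ for all $u,v\in\V$, and if every non-constant \iid\ process is aperiodic. It is \textbf{amenable} if there are finite non-empty sets $F_n\subset\V$ with $|gF_n\triangle F_n|=o(|F_n|)$ for each $g\in\Gamma$. We assume both from now on. Stabilizers are then compact, and the mass-transport principle holds: $\sum_vf(v_0,v)=\sum_vf(v,v_0)$ for every diagonally invariant $f\ge0$ (see \cite[Chapter~8]{LP}).

Fix an invariant metric on $\V$ whose balls $B_r(v)$ are finite. To obtain one, enumerate the orbits of pairs of sites, join the pairs in the $i$-th orbit by edges of length $i$, and take the path metric. For $C\subset\V$, put
\[ \inte_rC:=\{v: B_r(v)\subset C\}\qquad\text{and}\qquad \partial_rC:=C\setminus\inte_rC. \]
If $F\subset\V$ is finite and $\Gamma_{v_0}$-invariant, let $F(v):=gF$, where $gv_0=v$. By mass transport, every site lies in exactly $|F|$ of the sets $F(v)$.

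\head{Finitary factors}
The symbol $\star$ stands for an undefined value. We write $x\preceq x'$ if $x'$ agrees with $x$ wherever $x\neq\star$. The \textbf{uncertainty} of a process $Y$ is $\Pr(Y_{v_0}=\star)$. A \textbf{block code} of radius $r$ is a measurable equivariant map whose output at $v$ depends only on the input in $B_r(v)$. The image of a process under a block code is a \textbf{block factor}.

A countable-valued process $X$ is a \textbf{finitary factor} of $Y$ if there are block factors $X^{(n)}\preceq X$ of $Y$ whose uncertainties tend to zero. These can always be taken finite-valued. This is equivalent to the stopping-time definition in~\cite{MS}: set $X^{(n)}_v:=a$ when $\Pr(X_v=a\mid Y_{B_n(v)})=1$. If no joint law is specified, we mean that some process with the law of $X$ has this property. Two processes are \textbf{finitarily isomorphic} if they can be joined so that each is a finitary factor of the other.

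The letter $U$ always denotes an \iid\ process of uniform variables on $[0,1]$. Any \iid\ process is a sitewise function of $U$, so its finitary factors are finitary factors of $U$.

\head{Entropy}
Let $H$ denote Shannon entropy, and let $H_2(p)$ be the entropy of a Bernoulli variable with parameter $p$. If $H(Y_{v_0})<\infty$, then $h(Y):=\inf_FH(Y_F)/|F|$, where $F$ ranges over finite non-empty sets. In general, $h(Y)$ is the supremum of $h$ over the factors of $Y$ with finite single-site entropy. We use two facts from \cite[Proposition~5.3, Lemma~5.4 and Corollary~5.6]{MS}:
\begin{enumerate}[(E1)]
\item A factor of $Y$ has entropy at most $h(Y)$.
\item There are finite $\Gamma_{v_0}$-invariant sets $F_n$ such that $|gF_n\triangle F_n|=o(|F_n|)$ for each $g\in\Gamma$, and $H(Y_{F_n})/|F_n|\to h(Y)$ whenever $H(Y_{v_0})<\infty$.
\end{enumerate}
For processes with finite single-site entropy, the definition gives
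\begin{equation}\label{eq:subadd}
h(Y,Y')\le h(Y)+H(Y'_{v_0}\mid Y_{v_0}).
\end{equation}
Identify countable alphabets with subsets of $\N$, and define the \textbf{truncation} $Y^{[k]}_v:=\min\{Y_v,k\}$. Then
\begin{equation}\label{eq:trunc}
h(Y^{[k]})\to h(Y)\qquad\text{as }k\to\infty.
\end{equation}
Indeed, let $Y'$ be a factor of $Y$ with $H(Y'_{v_0})<\infty$, and let $Y''_v$ be the conditional law of $Y'_v$ given $Y^{[k]}$ on $B_k(v)$. Then $Y''$ is a finite-valued factor of $Y^{[k]}$, and $H(Y'_{v_0}\mid Y''_{v_0})\to0$. Thus $h(Y')\le h(Y^{[k]})+o(1)$ by~\eqref{eq:subadd}.

\begin{lemma}\label{lem:positive}
A non-constant countable-valued finitary factor $X$ of $U$ has positive entropy.
\end{lemma}
\begin{proof}
We may assume that $X$ takes exactly two values. There are $r$ and $p>0$ such that each value of $X_v$ is forced by $U_{B_r(v)}$ with probability at least $p$. Any finite $F$ contains a set $S$ of at least $|F|/|B_{2r}(v_0)|$ sites whose $r$-balls are disjoint. Every word on $S$ has probability at most $(1-p)^{|S|}$, so $H(X_F)\ge-|S|\log(1-p)$.
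\end{proof}

The following two results are used only in Section~\ref{sec:completing}, and the second only when $h(X)=\infty$.

\begin{thm}[{\cite[Theorems~1.4 and~1.2]{MS}}]\label{thm:MS}\leavevmode
\begin{enumerate}[(a)]
\item Countable-valued \iid\ processes of equal entropy, each taking more than two values, are finitarily isomorphic.
\item For any countable-valued finitary factor $X$ of $U$ and any $\epsilon>0$, there is a process $X'$ with $H(X'_{v_0})\le\epsilon$ such that $(X,X')$ is finitarily isomorphic to a countable-valued \iid\ process.
\end{enumerate}
\end{thm}

\head{Markov random fields}
A countable-valued process $Z$ is a \textbf{Markov random field} of range $r$ if, for every finite $\Lambda$, the conditional law of $Z_\Lambda$ given $Z_{\V\setminus\Lambda}$ depends only on the sites within distance $r$ of $\Lambda$. A finite-valued process has \textbf{finite energy} if, for some $c>0$, every letter has conditional probability at least $c$ at $v_0$ given all other sites. We say that $Z$ has \textbf{sparse markers} if, for every $\beta>0$, it has a finite-valued aperiodic block factor $M$ with $H(M_{v_0})\le\beta$.

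\head{Tilings}
A \textbf{tiling} is an invariant random family of disjoint, finite, linearly ordered subsets of $\V$, called tiles. It need not cover $\V$. We write $C(v_0)$ for the tile containing $v_0$, if there is one. For any non-negative process $f$, mass transport gives
\begin{equation}\label{eq:mtp}
\E\big[f_{v_0};\,v_0\text{ is covered}\big]=\E\Big[\frac1{|C(v_0)|}\sum_{v\in C(v_0)}f_v;\,v_0\text{ is covered}\Big].
\end{equation}
A sequence of tilings $(\cT_n)_{n\ge2}$ is \textbf{F{\o}lner} if $\cT_n$ covers $v_0$ with probability at least $1-1/n$ and each of its tiles satisfies $|\partial_nC|\le|C|/n$. Each tile of $\cT_n$ then contains a ball of radius $n$, so the minimal tile size tends to infinity. When such a sequence is under discussion, $o(1)$ and ``with high probability'' refer to $n\to\infty$ with all other parameters fixed. For example, \eqref{eq:mtp} shows that $v_0\in\inte_rC(v_0)$ with high probability for every fixed $r$.

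An element of $\Gamma$ which preserves an ordered finite set fixes it pointwise. Hence any choice made for one ordered set in each orbit extends equivariantly to all of them. All choices on tiles below are made in this way.

\section{Tilings and entropy}\label{sec:tilings}

The lemmas in this section are versions of standard tools for amenable groups~\cite{OW}. We prove them because we need them for permutation groups, and for tilings which depend on the process being coded.

\subsection{Tilings from markers}
A tiling is a block factor of $M$ if its tiles have bounded diameter and $M$ decides whether an ordered set is a tile by looking within a bounded distance of it. The use of randomly ordered types in the next proof is in the spirit of Ab\'ert and Weiss~\cite{AW}.

\begin{lemma}\label{lem:tilings}
Every finite-valued aperiodic process $M$ has a F{\o}lner sequence of tilings, each of which is a block factor of $M$.
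\end{lemma}
\begin{proof}
Fix $n$, put $b:=|B_n(v_0)|$, and let $\delta>0$ be small. By (E2), there is a finite $\Gamma_{v_0}$-invariant set $F$ with $|F(v)\triangle F|\le\delta|F|$ for all $v\in B_n(v_0)$. Choose $L\ge n$ with $F\subset B_L(v_0)$.

The \emph{type} of $v$ at radius $\rho$ is the $\Gamma$-orbit of the pattern $M_{B_\rho(v)}$, rooted at $v$. There are finitely many types at each radius. If $u\ne v$ have the same type at every radius, then compactness gives $g\in\Gamma$ with $gu=v$ and $gM=M$. By aperiodicity, we can therefore fix $\rho$ so that the event $G$ that all sites of $B_{2L}(v_0)$ have distinct types has probability at least $1-\delta$.

Given a linear order on the types, let $\pi(v)$ be the site of $F(v)$ with the least type, provided that this site is unique. Call the fibers of $\pi$ \emph{cells}. They have diameter at most $2L$. Suppose that $G$ holds, that $v\in B_n(v_0)$, and that the order is chosen uniformly at random. Then $\pi(v)\ne\pi(v_0)$ exactly when the least site of $F(v)\cup F$ lies in $F(v)\triangle F$, which has probability at most $\delta$. Hence we can fix an order for which $v_0$ lies in $\partial_nC$ for some cell $C$ with probability at most $(1+b)\delta$.

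The tiles are the cells $C$ whose sites have distinct types and which satisfy $|\partial_nC|\le|C|/n$. We order their sites by type. On $G$, the cell of $v_0$ exists and its sites have distinct types. By~\eqref{eq:mtp} for the cells and Markov's inequality, $v_0$ is uncovered with probability at most $\delta+n(1+b)\delta$. This is at most $1/n$ when $\delta$ is small.
\end{proof}

\subsection{Typical words}
For a finite-valued process $(Y,Y')$, write $h(Y\mid Y'):=h(Y,Y')-h(Y')$.

\begin{lemma}\label{lem:typical}
Let $(Y,Y')$ be a finite-valued ergodic process and let $\gamma>0$. To each finite set $C$ and each word $y'$ on $C$, one can equivariantly assign a set $\cW_C(y')$ of words on $C$ so that, for every F{\o}lner sequence of tilings jointly invariant with $(Y,Y')$:
\begin{enumerate}[(i)]
\item If $n$ is large, then $|\cW_C(y')|\le e^{(h(Y\mid Y')+\gamma)|C|}$ for all tiles $C$ and all $y'$.
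\item With high probability, $Y_C\in\cW_C(Y'_C)$ for $C=C(v_0)$.
\end{enumerate}
\end{lemma}

When $Y'$ is constant, we write $\cW_C$ and call its elements the \textbf{$\gamma$-typical} words of $Y$.

\begin{proof}
By (E2), there is a finite $\Gamma_{v_0}$-invariant set $F$ such that
\[ m:=H(Y_F\mid Y'_F)/|F|\le h(Y\mid Y')+\gamma/3. \]
Choose $L$ with $F\subset B_L(v_0)$. Define
\[ \ell_v(y,y'):=-\frac1{|F|}\log\Pr\big(Y_{F(v)}=y_{F(v)}\mid Y'_{F(v)}=y'_{F(v)}\big), \]
with the value $\infty$ if this pair of words on $F(v)$ has probability zero. Let
\[ \cW_C(y'):=\Big\{y:\sum_{v\in\inte_LC}\ell_v(y,y')\le(m+\gamma/3)|C|\Big\}. \]

For (i), suppose that $\cW_C(y')$ is non-empty, and let $\hat Y$ be uniform on it. Let $q$ be the size of the alphabet of $Y$. Each site of $\inte_{2L}C$ lies in exactly $|F|$ of the sets $F(v)$ with $v\in\inte_LC$. Shearer's inequality, followed by the fact that entropy is at most cross-entropy, gives
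\begin{align*}
\log|\cW_C(y')|&\le\frac1{|F|}\sum_{v\in\inte_LC}H(\hat Y_{F(v)})+|\partial_{2L}C|\log q\\
&\le\E\sum_{v\in\inte_LC}\ell_v(\hat Y,y')+|\partial_{2L}C|\log q\ \le\ (m+\gamma/3+o(1))|C|.
\end{align*}

For (ii), note that $\ell_v:=\ell_v(Y,Y')$ is a bounded non-negative process with mean $m$. It suffices to show that its average over $C(v_0)$ tends to $m$ in probability. The element of least norm in the closed convex hull of $\{\ell_v\}_{v\in\V}$ in $L^2$ is $\Gamma$-invariant, so it equals $m$ by ergodicity. Given $\delta>0$, some finite convex combination of the $\ell_v$ is therefore within $\delta$ of $m$ in $L^2$. After averaging over $\Gamma_{v_0}$, we obtain an invariant stochastic kernel $a$, of some finite range $s$, such that $\bar\ell_v:=\sum_wa(v,w)\ell_w$ satisfies $\E|\bar\ell_{v_0}-m|\le\delta$. By mass transport, $a$ is doubly stochastic, so
\[ \Big|\sum_{v\in C}\bar\ell_v-\sum_{v\in C}\ell_v\Big|\le\|\ell_{v_0}\|_\infty|\partial_sC|. \]
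Applying~\eqref{eq:mtp} to $|\bar\ell_v-m|$, we get
\[ \E\Big[\Big|\frac1{|C(v_0)|}\sum_{v\in C(v_0)}\ell_v-m\Big|;\,v_0\text{ is covered}\Big]\le\delta+o(1). \]
Since $\delta$ is arbitrary, (ii) follows.
\end{proof}

\subsection{Bounding entropy by enumeration}
Let $Y$ take values in $\{0,\dots,q-1\}$, where $q\ge2$. Let $\Xi$ be a process with $H(\Xi_{v_0})<\infty$ which equivariantly determines a tiling, together with an enumeration of the $q^{|C|}$ words on each tile $C$. Let $N_C\ge1$ be the position of $Y_C$ in this enumeration. Define the \textbf{rate}
\[ R:=\begin{cases}\dfrac{\log N_{C(v_0)}}{|C(v_0)|}&\text{if $v_0$ is covered},\\[2mm] \log q&\text{otherwise}.\end{cases} \]
Note that $0\le R\le\log q$. Define the \textbf{digit process} $D$ as follows. On each tile $C$, write $N_C-1$ in base $q$ on the first $\max\{1,\lceil\log_qN_C\rceil\}$ sites, and write $\star$ on the rest. At uncovered sites, set $D_v:=Y_v$. Then $Y$ is a factor of $(\Xi,D)$.

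\begin{lemma}\label{lem:rate}
If every tile has at least $m\ge2$ sites, then
\[ \Pr(D_{v_0}\ne\star)\log q\le\E R+\frac{\log q}m\qquad\text{and}\qquad h(Y)\le h(\Xi)+\E R+\frac{\log q}m+H_2(1/m). \]
\end{lemma}
\begin{proof}
The first inequality follows from~\eqref{eq:mtp}. Let $O_v$ indicate that $D_v\ne\star$, and let $T_v$ indicate that $v$ holds the last digit of a tile. Then $O$ is a factor of $(\Xi,T)$, and $\Pr(T_{v_0}=1)\le1/m$ by~\eqref{eq:mtp}. Using (E1) and~\eqref{eq:subadd},
\[ h(Y)\le h(\Xi,O)+H(D_{v_0}\mid O_{v_0})\le h(\Xi)+H_2(1/m)+\Pr(D_{v_0}\ne\star)\log q.\qedhere \]
\end{proof}

We specify an enumeration by saying which sets of words come first. Within each set, and among the remaining words, we use lexicographic order. Along a F{\o}lner sequence with $q$ fixed, the lemma reads $h(Y)\le h(\Xi)+\E R+o(1)$.

\section{A coding theorem for sources with sparse markers}\label{sec:coding}

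\begin{thm}\label{thm:coding}
Let $Z$ be an ergodic Markov random field with $H(Z_{v_0})<\infty$ which has sparse markers. Let $X$ be a countable-valued finitary factor of an \iid\ process with $h(X)\le h(Z)$. Then $X$ is a finitary factor of $Z$.
\end{thm}

Fix such $Z$ and $X$, and write $h:=h(Z)$. By Lemma~\ref{lem:positive}, we may assume that $h>0$. Take $U$ independent of $Z$. Since $\V$ is infinite, $U$ is weakly mixing, so $(Z,U)$ and all of its factors are ergodic.

A \textbf{realization} is a finitary factor of $(Z,U)$ with the law of $X$. Realizations exist by assumption. A \textbf{partial code} is a block code $\phi$, defined on configurations of $Z$, with finitely many output symbols, each of which is $\star$ or a letter of $X$. We call $\phi$ \textbf{extendable} if
\begin{itemize}
\item $h(\phi(Z))<h$, and
\item $\phi(Z)\preceq X$ for some realization $X$.
\end{itemize}

\begin{lemma}[improvement step]\label{lem:improve}
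Let $\phi$ be an extendable partial code and let $0<\epsilon<1$. There is an extendable partial code $\phi'$ such that $\phi(Z)\preceq\phi'(Z)$ and $\phi'(Z)$ has uncertainty at most $3\epsilon$.
\end{lemma}

The realization which witnesses that $\phi'$ is extendable will differ from the one for $\phi$. We do not need these realizations to converge.

\begin{proof}[Proof of Theorem~\ref{thm:coding}, assuming Lemma~\ref{lem:improve}]
The constant code $\star$ is extendable. Iterating the lemma gives extendable partial codes with $\phi_1(Z)\preceq\phi_2(Z)\preceq\cdots$ and with uncertainties $\epsilon_j\to0$. The pointwise limit $X^\infty$ is a finitary factor of $Z$. For each $j$, some realization agrees with $X^\infty$ wherever $\phi_j(Z)\ne\star$. Thus, for every finite $F$, the laws of $X^\infty_F$ and $X_F$ are within total variation distance $|F|\epsilon_j$. Hence $X^\infty$ has the law of $X$.
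\end{proof}

\subsection{The marriage lemma}
We use the following form of the marriage lemma of Keane and Smorodinsky~\cite{KS77}; compare \cite[Lemma~3.8]{MS}.

\begin{lemma}\label{lem:marriage}
Let $\lambda$ be a finite measure on $\cZ\times\cQ$, with $\cZ$ countable and $\cQ$ finite. There is a measure $\lambda'\ll\lambda$ with the same marginals such that at most $|\cQ|$ elements $z\in\cZ$ have $\lambda'(z,x)>0$ for more than one $x\in\cQ$.
\end{lemma}
\begin{proof}
The measures $\lambda'\ll\lambda$ with the given marginals form a convex set which is compact under pointwise convergence. Take an extreme point, and view its support as a bipartite graph. This graph has no cycle, since we could otherwise add and subtract a small mass alternately along the cycle, in either direction. For each $z$ of degree at least two, join two of its neighbors by an edge. The resulting multigraph on $\cQ$ has no cycle, so it has at most $|\cQ|$ edges.
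\end{proof}

\subsection{Making room}
A good block approximation of $X$ may have entropy $h$ or more. We lower its entropy by reverting to $\phi(Z)$ on a small proportion of the sites. This device comes from the Keane--Smorodinsky argument; see \cite[Lemma~3.13]{MS}.

\begin{lemma}\label{lem:room}
Let $\phi$ be an extendable partial code, let $X$ be a realization with $\phi(Z)\preceq X$, and let $0<\epsilon<1$. There is a finite-valued block factor $X^*$ of $(Z,U)$, with uncertainty at most $\epsilon$, such that $\phi(Z)\preceq X^*\preceq X$ and $h(X^*)<h$.
\end{lemma}
\begin{proof}
Put $h_0:=h(\phi(Z))$, $\eta:=\epsilon/3$ and $\gamma:=\eta(h-h_0)/4$. Since $X$ is a finitary factor of $(Z,U)$, there is a finite-valued block factor $X^+$ of $(Z,U)$ with $\phi(Z)\preceq X^+\preceq X$ whose uncertainty $p$ satisfies $p\le\eta$ and $H_2(p)\le\gamma$. This process is determined by a truncation of $X$ and the positions of its own stars. By~\eqref{eq:subadd},
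\[ h(X^+)\le h(X)+H_2(p)\le h+\gamma. \]

Let $M$ be a finite-valued aperiodic block factor of $Z$ with $H(M_{v_0})\le\gamma$, and take tilings $\cT_n$ from Lemma~\ref{lem:tilings}. Call a tile \emph{skipped} if the value of $U$ at its first site is at most $\eta$. Let $X^*$ equal $X^+$ on the tiles which are not skipped, and $\phi(Z)$ elsewhere. Then $X^*$ is a block factor of $(Z,U)$ with $\phi(Z)\preceq X^*\preceq X$, and its uncertainty is at most $2\eta+o(1)$.

Apply Lemma~\ref{lem:rate} with $Y=X^*$ and $\Xi=M$. On each tile, enumerate first the $\gamma$-typical words of $\phi(Z)$, and then those of $X^+$. Outside an event of probability $o(1)$, the rate is at most $h_0+\gamma$ if $C(v_0)$ is skipped, and at most $h+2\gamma+o(1)$ otherwise. The tiling is independent of $U$, so $C(v_0)$ is skipped with probability $\eta+o(1)$. Therefore
\[ h(X^*)\le\gamma+\eta(h_0+\gamma)+(1-\eta)(h+2\gamma)+o(1)\le h-\gamma+o(1). \]
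Any large $n$ gives the required process.
\end{proof}

\subsection{Proof of Lemma~\ref{lem:improve}}
Let $X$ be a realization with $\phi(Z)\preceq X$, and let $X^*$ be given by Lemma~\ref{lem:room}. Choose $\kappa$ and $\beta$ with
\[ \max\{h(X^*),h(\phi(Z))\}<\kappa<h\qquad\text{and}\qquad\beta:=\epsilon(h-\kappa)/3. \]
Let $M=M(Z)$ be a finite-valued aperiodic block factor of $Z$ with $H(M_{v_0})\le\beta$. Let $r$ be an upper bound for the Markov range of $Z$ and for the radii of $\phi$, $X^*$ and $M$. Only now do we take tilings $\cT_n$ from $M$ by Lemma~\ref{lem:tilings}, so that the tiles are large compared with $r$. We construct $\phi'$ from $\cT_n$ and show that it works for large $n$.

For a finite ordered set $C$, write $J:=\inte_rC$ and $I:=\inte_{2r}C$. By the triangle inequality,
\begin{equation}\label{eq:buffer}
v\notin J\quad\Longrightarrow\quad B_r(v)\cap I=\emptyset.
\end{equation}
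Let $\cQ_C$ consist of the restrictions to $J$ of the $\gamma$-typical words of $X^*$ and of $\phi(Z)$. If $\gamma$ is a small enough constant, Lemma~\ref{lem:typical} shows that, for large $n$,
\begin{equation}\label{eq:list}
|\cQ_C|\le e^{\kappa|C|}\qquad\text{for every tile }C.
\end{equation}
It also shows that, with high probability, both $X^*_J$ and $\phi(Z)_J$ belong to $\cQ_C$ for $C=C(v_0)$.

\head{A new coupling on a finite set}
Fix a deterministic ordered set $C$. In this step we do not condition on $C$ being a tile. Define
\[ Q_C:=\begin{cases}X^*_J&\text{if }X^*_J\in\cQ_C,\\ \phi(Z)_J&\text{otherwise}.\end{cases} \]
This is a function of $(Z_C,U_C)$, and almost surely
\begin{equation}\label{eq:sandwich}
\phi(Z)_J\preceq Q_C\preceq X_J.
\end{equation}
A word $z$ on $C$ determines $\phi(z)_J$ and $M(z)_J$. Its \textbf{frame} is the pair
\[ \xi(z):=\big(z_{C\setminus I},\,M(z)_J\big). \]
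Call $z$ \textbf{regular} if $\phi(z)_J\in\cQ_C$. If $Z_C$ is regular, then $Q_C\in\cQ_C$ whatever the value of $U_C$. This is the reason for reverting to $\phi(Z)_J$ in the definition of $Q_C$.

Let $\lambda$ be the law of $(Z_C,Q_C)$. For each frame, apply Lemma~\ref{lem:marriage} to the part of $\lambda$ carried by the regular words with that frame. Leave $\lambda$ unchanged on the irregular words. Denote the resulting probability measure by $\lambda'$. A regular word $z$ is \textbf{committed} to $x$ if $x$ is the only word with $\lambda'(z,x)>0$, and it is \textbf{undecided} if there are several. We have:
\begin{enumerate}[(M1)]
\item $\lambda'\ll\lambda$. In particular, $\lambda'(z,x)>0$ implies $\phi(z)_J\preceq x$, and it implies $x\in\cQ_C$ if $z$ is regular.
\item Each of $z$ and $(\xi(z),x)$ has the same law under $\lambda'$ as under $\lambda$.
\item There are at most $|\cQ_C|$ undecided words with any given frame.
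\end{enumerate}

\head{The construction of $\phi'$}
If $C$ is a tile and $Z_C$ is committed to $x$, set $\phi'(Z)_J:=x$. At all other sites, let $\phi'(Z)$ equal $\phi(Z)$. Then $\phi'$ is a partial code whose alphabet does not depend on $n$. By (M1), $\phi(Z)\preceq\phi'(Z)$.

\head{The new realization}
Define $(\hat Z,\hat U)$ by keeping $(Z,U)$ at uncovered sites and doing the following on each tile $C$:
\begin{enumerate}[(1)]
\item Draw $x$ from $\lambda'(\,\cdot\mid Z_C)$.
\item Draw $(\hat Z_C,\hat U_C)$ from the law of $(Z_C,U_C)$ conditioned on the frame having its current value and on $Q_C=x$.
\end{enumerate}
The value of $U$ at the first site of $C$ supplies the randomness for both draws. Thus $(\hat Z,\hat U)$ is a block factor of $(Z,U)$.

We claim that $(\hat Z,\hat U)$ has the same law as $(Z,U)$. For a deterministic ordered set $C$, let $\theta_C$ be the map which performs (1) and (2) on $C$ if $C$ is a tile, and does nothing otherwise. Let $\cG$ be the $\sigma$-algebra generated by $Z_{\V\setminus I}$, $M_J$ and $U_{\V\setminus C}$. The map $\theta_C$ changes none of these variables. By~\eqref{eq:buffer}, they determine all of $M$, and hence the tiling. The Markov property shows that the conditional law of $(Z_C,U_C)$ given $\cG$ is its conditional law given the frame $\xi(Z_C)$. By (M2), the procedure (1)--(2) preserves this conditional law. Hence $\theta_C$ preserves the law of $(Z,U)$.

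Now apply the maps $\theta_C$ one after another, in some enumeration of the countably many finite ordered sets. The tiling never changes, and each site is modified at most once. The finite compositions preserve the law of $(Z,U)$, and at each site they eventually agree with $(\hat Z,\hat U)$. This proves the claim.

Let $\hat X$ and $\hat Q_C$ be obtained from $(\hat Z,\hat U)$ by the maps which produce $X$ and $Q_C$ from $(Z,U)$. By the claim, $\hat X$ is a realization. We check that $\phi'(Z)\preceq\hat X$.

On a tile $C$, the word $\hat Q_C$ is the word $x$ drawn in (1), so $\lambda'(Z_C,\hat Q_C)>0$. If $Z_C$ is committed, then $\phi'(Z)_J=\hat Q_C$. Otherwise, $\phi'(Z)_J=\phi(Z)_J\preceq\hat Q_C$ by (M1). In both cases, $\hat Q_C\preceq\hat X_J$ by~\eqref{eq:sandwich} and the claim. Next, suppose that $v$ lies in none of the sets $J$. The processes $\hat Z$ and $Z$ differ only on the sets $I$, so~\eqref{eq:buffer} gives
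\[ \phi'(Z)_v=\phi(Z)_v=\phi(\hat Z)_v\preceq\hat X_v. \]

\head{The entropy of $\phi'(Z)$}
If $Z_C$ is regular, then $\phi'(Z)_J\in\cQ_C$, whether or not $Z_C$ is committed. Moreover, $Z_{C(v_0)}$ is regular with high probability. Apply Lemma~\ref{lem:rate} with $Y=\phi'(Z)$ and $\Xi=M$, enumerating first the words whose restriction to $J$ lies in $\cQ_C$. By~\eqref{eq:list} and the bound $|C\setminus J|\le|C|/n$, there are at most $e^{(\kappa+o(1))|C|}$ of these. Thus
\[ h(\phi'(Z))\le\beta+\kappa+o(1), \]
which is less than $h$ for large $n$. So $\phi'$ is extendable.

\head{The uncertainty of $\phi'(Z)$}
Let $p_n$ be the probability that $v_0$ is covered and $Z_{C(v_0)}$ is undecided. We first show that
\begin{equation}\label{eq:undecided}
p_n\le\epsilon+o(1).
\end{equation}
The idea is that undecided words are few, so they would allow us to compress $Z$ if they occurred often.

By~\eqref{eq:trunc}, there is a truncation $Y$ of $Z$, not depending on $n$, with $h-\beta\le h(Y)\le h$. Let $Z^\partial$ equal $\star$ on the sets $I$ and equal $Z$ elsewhere. The event $A:=\{Z^\partial_{v_0}\ne\star\}$ has probability $o(1)$. Writing $\mu$ for the law of $Z_{v_0}$ and using $H(Z_{v_0})<\infty$, we get
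\[ H(Z^\partial_{v_0})\le H_2(\Pr(A))+\E[-\log\mu(Z_{v_0});A]=o(1). \]
Hence $\Xi:=(M,Z^\partial)$ has entropy at most $\beta+o(1)$. It determines the tiling and the frame of every tile.

On each tile, enumerate first the truncations of the undecided words with the observed frame, and then the $\beta$-typical words of $Y$. By (M3) and~\eqref{eq:list}, the rate is at most $\kappa$ when $Z_{C(v_0)}$ is undecided. With high probability, it is at most $h+\beta+o(1)$ in any case. Lemma~\ref{lem:rate} gives
\[ h-\beta\le h(Y)\le\beta+p_n\kappa+(1-p_n)(h+\beta)+o(1). \]
Therefore $p_n(h-\kappa)\le3\beta+o(1)$, which is~\eqref{eq:undecided}.

With high probability, $v_0$ lies in the set $J$ of a tile $C$ on which $Z_C$ is regular. If $\phi'(Z)_{v_0}=\star$ in this case, then either $Z_C$ is undecided or $\hat Q_C$ has a star at $v_0$. The configurations $(\hat Z,\hat U)$ and $(Z,U)$ have the same law and the same tiling. So the latter event has the same probability as the corresponding event for $Q_C$. Since $Q_C=X^*_J$ with high probability, this probability is at most $\epsilon+o(1)$. Together with~\eqref{eq:undecided}, we conclude that $\phi'(Z)$ has uncertainty at most $2\epsilon+o(1)$. \qed

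\section{Sparse markers}\label{sec:markers}

\begin{lemma}\label{lem:markers}
A process $Z$ has sparse markers in each of the following cases:
\begin{enumerate}[(i)]
\item $Z$ is a countable-valued \iid\ process which takes infinitely many values.
\item $Z$ is as in Theorem~\ref{thm:markov}(a), and $h(Z)>0$.
\item $Z$ is as in Theorem~\ref{thm:markov}(b), and $h(Z)>0$.
\end{enumerate}
\end{lemma}
\begin{proof}
In each case, we construct an aperiodic $\{0,1\}$-valued block factor $M$ for which $\Pr(M_{v_0}=1)$ is as small as we wish.

(i) Let $M$ mark the occurrences of a letter of small positive probability. This is a non-constant \iid\ process, so it is aperiodic because $\Gamma$ is nice.

(ii) Let $r$ be the range of $Z$, and let $\Lambda^+$ denote the $r$-neighborhood of $\Lambda$. There is a finite $\Lambda$ such that $Z_{\Lambda^+\setminus\Lambda}$ does not determine $Z_\Lambda$. Otherwise, $H(Z_F)\le|\partial_rF|\,H(Z_{v_0})$ for all finite $F$, and amenability gives $h(Z)=0$. Choose a word $\alpha$ on $\Lambda^+$, of positive probability, whose restriction to $\Lambda$ has conditional probability $t<1$ given its restriction to $\Lambda^+\setminus\Lambda$. By the Markov property, $\alpha$ occurs on $m$ given disjoint translates of $\Lambda^+$ with probability at most $t^m$.

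An ergodic process of positive entropy has no atoms. Hence $\alpha$ extends to a finite word of arbitrarily small positive probability. Let $M$ mark the occurrences of this word. By ergodicity, almost surely $M_v=1$ for some $v$. If $g\ne1$ fixes $M$, then $M_{g^kv}=1$ for all $k$. Since $g$ has infinite order, $\alpha$ then occurs on infinitely many disjoint translates of $\Lambda^+$, which depend only on $g$ and $v$. This has probability zero for each of the countably many pairs $(g,v)$.

(iii) Fix distinct letters $a,b$ and a large $r$, and let $c$ be the finite energy constant. Set $M_v:=1$ if $Z_v=b$ and $Z$ equals $a$ on $B_r(v)\setminus\{v\}$, and $M_v:=0$ otherwise. Then $\Pr(M_{v_0}=1)\le(1-c)^{|B_r(v_0)|}$, which tends to zero as $r\to\infty$.

If $Z$ equals $a$ on $B_r(w)\setminus\{w\}$, then changing $Z_w$ from $a$ to $b$ changes $M_w$ and no other value of $M$. Consequently, if $E,E'$ are finite and $w\in E\triangle E'$, the event
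\begin{equation}\label{eq:sums}
\sum_{v\in E}M_v\ne\sum_{v\in E'}M_v
\end{equation}
has conditional probability at least $c^{|B_r(v_0)|}$ given $Z$ outside $B_r(w)$. Now let $(E_i,E'_i)$ be a sequence of pairs of finite sets for which $\bigcup_i(E_i\triangle E'_i)$ is infinite. Along a subsequence, we can choose $w_i\in E_i\triangle E'_i$ at distance more than $2r$ from all earlier sets. It follows that, almost surely, \eqref{eq:sums} holds for some pair in the sequence. In that case, no $g$ with $gE_i=E'_i$ for all $i$ can fix $M$. It remains to account for every $g\ne1$ using countably many such sequences.

If stabilizers are finite, then $\Gamma$ is countable. Each $g\ne1$ moves infinitely many sites $w_i$, since otherwise it would fix a two-valued \iid\ process with positive probability. Take $E_i=\{w_i\}$ and $E'_i=\{gw_i\}$.

For a graph with uniquely centered balls, fix $u\ne v$, and let $E_i$ and $E'_i$ be the graph balls of radius $i$ around $u$ and $v$. Their symmetric difference is non-empty, and it leaves every finite set as $i\to\infty$. This sequence accounts for all $g$ with $gu=v$.
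\end{proof}

\section{Completing the proofs}\label{sec:completing}

In Theorems~\ref{thm:groups} and~\ref{thm:markov}, the condition $h(Z)\ge h(X)$ is necessary by (E1). We prove sufficiency.

\begin{proof}[Proof of Theorem~\ref{thm:markov}]
If $h(Z)=0$, then $X$ is constant by Lemma~\ref{lem:positive}. Otherwise, Lemma~\ref{lem:markers} and Theorem~\ref{thm:coding} apply.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}]
If $h(X)=\infty$, then the \iid\ process in Theorem~\ref{thm:MS}(b) has infinite entropy, and both parts follow from Theorem~\ref{thm:MS}. If $h(X)=0$, then $X$ is constant. Assume that $0<h(X)<\infty$.

For (i), we may assume that $h(Z)<\infty$, after replacing $Z$ by a truncation if necessary. Choose an \iid\ process of the same entropy which takes infinitely many values. It is finitarily isomorphic to $Z$ by Theorem~\ref{thm:MS}(a). It has $X$ as a finitary factor by Lemma~\ref{lem:markers}(i) and Theorem~\ref{thm:coding}.

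For (ii), choose an \iid\ process $Y$ with $h(Y)=h(X)$ which takes $q$ values, where $3\le q<\infty$. By (i), we may take $X$ to be a finitary factor of $Y$. Let $\beta>0$ be small. By Theorem~\ref{thm:MS}(a) and Lemma~\ref{lem:markers}(i), $Y$ has a finite-valued aperiodic finitary factor $M$ with $H(M_{v_0})\le\beta$. Take tilings $\cT_n$ from $M$ by Lemma~\ref{lem:tilings}. By~\eqref{eq:trunc}, there is $k$ such that
\[ h(Y\mid X^{[k]})=h(Y)-h(X^{[k]})\le\beta. \]

Apply Lemma~\ref{lem:typical} to $(Y,X^{[k]})$ with $\gamma=\beta$. On each tile $C$, enumerate first the words of $\cW_C(X^{[k]}_C)$. Let $D$ be the resulting digit process of $Y$, and put $X':=(M,D)$. By Lemma~\ref{lem:rate}, the probability $p:=\Pr(D_{v_0}\ne\star)$ satisfies $p\log q\le2\beta+o(1)$. Hence
\[ H(X'_{v_0})\le\beta+H_2(p)+p\log q\le\epsilon \]
if $\beta$ is small and then $n$ is large. The process $(X,X')$ is a finitary factor of $Y$. Conversely, $M$ gives the tiles, $X$ gives the enumerations, and $D$ then gives $Y$. So $Y$ is a block factor of $(X,X')$, and the two are finitarily isomorphic.
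\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
If $Z$ takes more than two values, apply Theorem~\ref{thm:main}(i). Otherwise, $Z$ is a finite-valued ergodic Markov random field with finite energy. Stabilizers are trivial, so Theorem~\ref{thm:markov}(b) applies.
\end{proof}

\section{Further remarks and open problems}\label{sec:open}

\subsection{Invertible codings}
Our codings lose no entropy, but we have no control over their fibers. By Gabor's example~\cite{Gab}, they cannot always have a finitary inverse. We were unable to decide the following intermediate statement, which would strengthen Theorem~\ref{thm:groups}.

\begin{quest}
Is every finite-valued finitary factor of an \iid\ process the image of an \iid\ process under a finitary map which is injective on a set of full measure?
\end{quest}

The two maps in Corollary~\ref{cor:ising} are constructed separately and need not be inverse to each other.

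\begin{quest}
Is the critical Ising model on $\Z^d$, $d\ge2$, finitarily isomorphic to an \iid\ process?
\end{quest}

\subsection{Coding radius}
Our proof gives no estimate on the coding radius, and at equal entropy heavy tails are sometimes unavoidable. If a finitary map between finite-valued \iid\ $\Z^d$-processes of equal entropy has a coding radius with a finite $d/2$-th moment, then the information functions of their marginals have equal variance. This is due to Harvey and Peres~\cite{HP} for $d=1$ and to Gabor~\cite{Gab2} in general.

\subsection{Other groups and sources}
Some assumption on the group or the source is needed in Theorem~\ref{thm:markov}. On $\Z\times\Z/2\Z$, repeat an \iid\ sequence on the two copies of $\Z$. This is an ergodic Markov random field of positive entropy, but all of its factors are fixed by the involution, so it has no non-constant \iid\ factor.

To allow two-valued sources in Theorem~\ref{thm:main}(i) for every nice amenable group, it would suffice to show that they have sparse markers. We have proved this only for the groups in Theorem~\ref{thm:markov}(b). Finally, our argument relies on F{\o}lner tilings, and it says nothing about the non-amenable case \cite[Questions~8.5 and~8.6]{MS}.

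\end{document}
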